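\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{te}{Theorem}[section]
\newtheorem{p}[te]{Proposition}
\newtheorem{lem}[te]{Lemma}
\newtheorem{co}[te]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[te]{Definition}
\newtheorem{pr}[te]{Problem}
\newtheorem{ob}[te]{Remark}

\numberwithin{equation}{section}

\title{The least discriminant of a stable bundle on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that for $N\ge3$ a semistable sheaf of slope $\mu$ on $\pp^N$, of any rank and in any characteristic, has normalized discriminant at least $\frac1{24}\|\mu\|^{(N-2)/(N-1)}$, where $\|\mu\|$ is the distance from $\mu$ to $\zz$. Tensor products of syzygy bundles reach this bound up to a factor $72N$. The least discriminant is therefore a H\"older continuous function of the slope, of exponent exactly $\frac{N-2}{N-1}$.

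We also compute this function when $N\mu$ is an integer, and we determine all pairs (slope, discriminant) that occur when $N$ is allowed to grow.
\end{abstract}

\maketitle

\section{Introduction}

We work on $\pp^N=\Proj R$, where $N\ge2$, $R:=K[X_0,\ldots,X_N]$, and the field $K$ is algebraically closed of arbitrary characteristic. The \emph{slope} and the \emph{discriminant} of a torsion-free sheaf $E$ of rank $r$ are the rational numbers
\[\mu(E):=\frac{c_1(E)}{r},\qquad
\Delta(E):=\frac{\mu(E)^2}{2}-\frac{\ch_2(E)}{r}.\]
Stability always means slope stability, and semistable sheaves are torsion-free. They satisfy Bogomolov's inequality $\Delta\ge0$ (see \cite{HL10,Lan04}). This paper is about the optimal form of that inequality.

\begin{pr}\label{problem}
Given $\mu\in\qq$, what is the infimum $\delta_N(\mu)$ of the discriminants of the semistable bundles of slope $\mu$ on $\pp^N$?
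\end{pr}

Up to normalization, $\delta_N$ is the Le Potier function of $\pp^N$ (compare \cite{FLZ22}). Our lower bounds hold for all semistable sheaves and our examples are locally free, so the results do not change if sheaves are allowed in its definition.

The examples come from the following theorem of Macias Marques and Mir\'o-Roig \cite[theorem~4.6]{MMR11}, also proved by Coand\u{a} \cite{Coa11}, which answers a question of Brenner \cite{Bre08}.

\begin{p}\label{syz}
If $N\ge3$, $d\ge1$ and $N+1\le n\le\binom{d+N}{N}$, then some family of $n$ monomials of degree $d$ in $R$ has a stable syzygy bundle.
\end{p}

A twist of the dual of such a bundle is the cokernel $S$ of a map $\OO(-d)\to\OO^n$. Hence
\begin{equation}\label{syzinv}
\mu(S)=\frac d{n-1},\qquad \Delta(S)=\frac{\mu(S)\big(d+\mu(S)\big)}2.
\end{equation}
For the largest $n$, the slope has order $d^{1-N}$ and the discriminant has order $d^{2-N}$. Our main result, theorem~\ref{main}, says that no semistable sheaf does better, except by a bounded factor. Writing $\|\mu\|$ for the distance from $\mu$ to $\zz$, we prove that
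\begin{equation}\label{intro}
\tfrac1{24}\,\|\mu\|^{\frac{N-2}{N-1}}\le\delta_N(\mu)\le 3N\,\|\mu\|^{\frac{N-2}{N-1}}
\qquad\text{for all $N\ge3$ and all $\mu\in\qq$.}
\end{equation}
It follows that $\delta_N$ is H\"older continuous of exponent $\frac{N-2}{N-1}$ and of no larger exponent. The theorem also gives the exact value of $\delta_N(\mu)$ when $N\mu\in\zz$. Finally, it shows that a rational pair $(\mu,\Delta)$ with $\mu\notin\zz$ belongs to a semistable bundle on some projective space if and only if $2\Delta>\|\mu\|(1-\|\mu\|)$. In characteristic zero all our examples can be taken stable.

\smallskip

On the complex plane, problem~\ref{problem} was solved by Dr\'ezet and Le Potier \cite{DLP85}. There the answer is discontinuous at the slope of each exceptional bundle. Their argument rests on a vanishing of $\mathrm{Ext}^2$ that fails already on $\pp^3$, as Gould explains in \cite{Gou22}. In higher dimension there are Macr\`i's inequality for $\ch_3$ on $\pp^3$ \cite{Mac14} and Koseki's improvement of Bogomolov's inequality on hypersurfaces \cite{Kos20}. The lower bounds for $\delta_N$ with $N\ge3$ that we know from the literature are at most linear in $\|\mu\|$ near the integers.

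The main work is the lower bound in~(\ref{intro}), and the sections follow the steps of its proof. Section~\ref{pencil} uses a pencil of lines to obtain a linear bound, which is sharp for the tangent bundle. This is the case $d=1$ of~(\ref{syzinv}). To reduce the general case to it, we push forward by the map $\pi$ that raises the coordinates to the power $d$. Section~\ref{tools} replaces a sheaf whose discriminant is too small by a sheaf $M$ for which all slopes of $\pi_*M$ are at most $-\frac1N$. Section~\ref{small} shows that if $M$ has slope very near zero, then $\pi_*M$ must have a subsheaf of slope greater than $-\frac1N$, a contradiction. Section~\ref{examples} contains the constructions and the main theorem.

Several ideas are borrowed. Section~\ref{pencil} combines the Grauert--M\"ulich construction \cite{OSS80} with the use of pencils as in \cite{Lan04}; in rank two, a bound of this kind is due to Ein \cite{Ein80}. The category in section~\ref{tools} is that of tilt stability \cite{BMT14}. The idea of controlling $\pi^*\pi_*M$ by filtering it with negative twists of translates of $M$ comes from Li's construction of stability conditions \cite{Li26}, and lemma~\ref{twist} is an analogue of what he calls the Bayer property. Thickened lines, which appear in section~\ref{small}, are also used to bound Harder--Narasimhan polygons in \cite{AC26}.

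\section{Semistable sheaves along a pencil of lines}
\label{pencil}

Put $Q:=T_{\pp^N}(-1)$. This is a stable bundle of slope $\frac1N$. The following standard facts will be used throughout.

\begin{ob}\label{facts}
Since $\Omega_{\pp^N}$ is semistable of negative slope, a semistable sheaf on $\pp^N$ stays semistable under Frobenius pull-back \cite[theorem~2.1]{MR83}. So in every characteristic, semistability is preserved by pull-back under $(X_0^d:\cdots:X_N^d)$, and by tensor products, symmetric powers and exterior powers, taken modulo torsion (\cite{RR84}, \cite[theorem~6.1]{Lan04}, \cite[chapter~3]{HL10}). In characteristic zero, tensor products of polystable bundles are polystable \cite[theorem~3.2.11]{HL10}.

Both $\mu$ and $\Delta$ are additive under tensor products of bundles. Twisting does not change $\Delta$, and $\Delta(E^\vee)=\Delta(E^{\vee\vee})\le\Delta(E)$.
\end{ob}

Let $Z$ be the variety of pairs $(x,L)$, where $L\subset\pp^N$ is a line and $x\in L$. Let $p$ and $q$ be its projections to $\pp^N$ and to the Grassmannian of lines. Its Picard group is generated by the pull-back $h$ of the hyperplane class and the pull-back $H$ of the Pl\"ucker class.

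\begin{lem}\label{sub}
Let $E$ be semistable of slope $\mu$, and let $F\subset p^*E$ be a subsheaf of rank $s$ with $c_1(F)=ah-bH$. Then $b\ge\frac N{N-1}(a-s\mu)$.
\end{lem}
\begin{proof}
The map $p$ identifies $Z$ with the bundle of lines in $Q$, and the tautological line subbundle has class $h-H$. Thus $p_*\OO_Z(b(H-h))$ is $\Sym^b(Q^\vee)$ for $b\ge0$, and is zero otherwise. The non-zero map $\det F\to p^*(\bigwedge^sE)^{\vee\vee}$ therefore forces $b\ge0$ and gives a non-zero section of
\[\big(\textstyle\bigwedge^sE\big)^{\vee\vee}\otimes\Sym^b(Q^\vee)\otimes\OO(b-a).\]
This sheaf is semistable, so its slope $s\mu-\frac bN+b-a$ is non-negative.
\end{proof}

Let $\Sigma\subset Z$ be the inverse image under $q$ of a pencil of lines. It is a plane blown up at a point. On $\Sigma$ we have $h^2=hH=1$, $H^2=0$ and $K_\Sigma=-2h-H$.

\begin{lem}\label{ruled}
Let $G$ be a torsion-free sheaf on $Z$ whose restriction to a general fibre of $q$ is $\OO(a)^s$, and write $c_1(G)=s(ah-bH)$ with $b\in\qq$. Then
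\[2\ch_2(G)\cdot\Sigma\le s(a^2-2ab).\]
\end{lem}
\begin{proof}
The claim is that $2s\ch_2(G)-c_1(G)^2$ is non-positive on $\Sigma$. It is invariant under twisting, so we take $a=-1$. Passing to $G^{\vee\vee}$ adds an effective cycle to $\ch_2$. Since $Z$ is homogeneous, this cycle meets $\Sigma$ non-negatively. So we may assume $G$ reflexive, hence locally free in codimension two. After a general translation of $\Sigma$, the sheaf $G$ is locally free along $\Sigma$, and restricts to $\OO(-1)^s$ on the general fibre of the ruling of $\Sigma$. Then $q_*(G|_\Sigma)=0$ and $R^1q_*(G|_\Sigma)$ has finite length. By Riemann--Roch,
\[0\ge\chi(G|_\Sigma)=\ch_2(G)\cdot\Sigma-\tfrac s2(1+2b).\qedhere\]
\end{proof}

\begin{p}\label{variance}
Let $E$ be semistable of rank $r$ and slope $\mu$, and let $\bigoplus_{i=1}^r\OO(a_i)$ be its restriction to a general line. Then
\[2\Delta(E)\ge\frac{N+1}{N-1}\cdot\frac1r\sum_{i=1}^r(a_i-\mu)^2
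\ge\frac{N+1}{N-1}\,\|\mu\|\big(1-\|\mu\|\big).\]
\end{p}
\begin{proof}
Let $\alpha_1>\cdots>\alpha_m$ be the distinct values of the $a_i$, with multiplicities $r_1,\ldots,r_m$, and put $\sigma:=\sum r_i(\alpha_i-\mu)^2$. The Harder--Narasimhan filtration on the generic fibre of $q$ extends to a filtration $0=F_0\subset\cdots\subset F_m=p^*E$ by saturated subsheaves. Write $c_1(F_i/F_{i-1})=r_i(\alpha_ih-\beta_iH)$, and put
\[u_k:=\sum_{i\le k}r_i(\alpha_i-\mu),\qquad w_k:=\sum_{i\le k}r_i\beta_i.\]
Then $u_m=w_m=0$, and $w_k\ge\frac N{N-1}u_k$ by lemma~\ref{sub}. Summation by parts gives
\[\sum_ir_i\alpha_i\beta_i=\sum_{k<m}(\alpha_k-\alpha_{k+1})w_k
\ge\tfrac N{N-1}\sum_{k<m}(\alpha_k-\alpha_{k+1})u_k=\tfrac N{N-1}\,\sigma.\]
By lemma~\ref{ruled}, $2\ch_2(E)\le\sum r_i(\alpha_i^2-2\alpha_i\beta_i)$. Hence
\[2r\Delta(E)=r\mu^2-2\ch_2(E)\ge-\sigma+\tfrac{2N}{N-1}\,\sigma=\tfrac{N+1}{N-1}\,\sigma.\]
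For the second inequality, twist so that $0\le\mu\le1$. Then $\sigma=r\mu(1-\mu)+\sum a_i(a_i-1)$, and the last sum is non-negative.
\end{proof}

\section{Some tools for small slopes}
\label{tools}

From here on it is convenient to work with negative slopes. For a torsion-free sheaf $M$ we define the integers
\[c(M):=-c_1(M),\qquad e(M):=-2\ch_2(M).\]
If $M$ has slope $-\nu<0$ and $d$ is any number, then
\begin{equation}\label{translate}
\Delta(M)-\frac{\nu(d+\nu)}2=\frac{e(M)-d\,c(M)}{2\operatorname{rk}M}.
\end{equation}
So the sign of $e-dc$ compares $\Delta(M)$ with the value~(\ref{syzinv}) for syzygy bundles of degree $d$. By the \emph{slopes} of $M$ we mean the slopes of its Harder--Narasimhan factors, each repeated according to its rank.

For a finite real sequence $x$ put $\Phi_x(t):=\sum_i\max(x_i-t,0)$. Write $x\prec y$ if $x$ and $y$ have the same length and the same sum, and $\Phi_x\le\Phi_y$. This is the usual order on Harder--Narasimhan polygons. If $x\prec y$, then
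\begin{equation}\label{area}
0\le2\int_{\mathbb{R}}\big(\Phi_y(t)-\Phi_x(t)\big)\,dt=\sum y_i^2-\sum x_i^2.
\end{equation}

\begin{ob}\label{order}
If a bundle on $\pp^1$ is an iterated extension of line bundles $\OO(y_i)$, its splitting type $a$ satisfies $a\prec y$. Suppose now that a torsion-free sheaf on $\pp^N$, with slopes $x$, is locally free along a line $L$, with splitting type $a$ on $L$. Then $x\prec a$. For a general line this follows by restricting the Harder--Narasimhan filtration, and for $L$ it follows by semicontinuity.
\end{ob}

\begin{lem}\label{squares}
Let $M$ be torsion-free, with slopes $x$ and with splitting type $a$ on a general line. Then
\[2\ch_2(M)\le\sum x_i^2\qquad\text{and}\qquad\sum a_i^2\le2\sum x_i^2+e(M).\]
\end{lem}
\begin{proof}
If $M$ is semistable of rank $r$ and slope $\mu$, proposition~\ref{variance} gives
\[0\le\sum a_i^2-r\mu^2\le2r\Delta(M)=r\mu^2+e(M),\]
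which contains both claims. In general, add these inequalities over the Harder--Narasimhan factors. By remark~\ref{order} and~(\ref{area}), $\sum a_i^2$ is at most the sum of the corresponding numbers for the factors.
\end{proof}

Let $\cF$ be the class of torsion-free sheaves with all slopes non-positive. Let $\cT$ be the class of coherent sheaves whose quotient by the torsion subsheaf has all slopes positive. These form a torsion pair. Hence the complexes $Y$ with $\cH^{-1}(Y)\in\cF$, $\cH^0(Y)\in\cT$ and no other cohomology form an abelian category $\cA$, the heart of a $t$-structure on $D^b(\pp^N)$ \cite{HRS96,BMT14}. Its short exact sequences are the exact triangles with all three terms in $\cA$. Note that $c_1\ge0$ on $\cA$.

\begin{defin}
Fix an integer $d\ge1$. For $Y\in\cA$ put $f(Y):=2\ch_2(Y)-d\,c_1(Y)$. We call $Y$ \emph{$d$-bounded} if $f(Y')\le0$ for every subobject $Y'\subset Y$ in $\cA$.
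\end{defin}

For $M\in\cF$ we have $f(M[1])=e(M)-d\,c(M)$. Since $f$ is additive, the $d$-bounded objects are closed under subobjects and extensions. They are also preserved by automorphisms of $\pp^N$.

\begin{lem}\label{minimal}
Let $M_0$ be semistable of slope $-\nu$, with $0<\nu\le\frac12$ and $e(M_0)<d\,c(M_0)$. Then there is a non-zero torsion-free sheaf $M$, with all slopes in $[-\nu,0)$, such that $e(M)<d\,c(M)$ and $M[1]$ is $d$-bounded.
\end{lem}
\begin{proof}
Consider a quotient of $M_0[1]$ in $\cA$, with kernel $Y$. The long exact cohomology sequence shows that it has the form $M[1]$, with $M\in\cF$, and that $M_0\to M\to\cH^0(Y)\to0$ is exact. Neither $M_0$ nor $\cH^0(Y)$ has a non-zero map to a semistable sheaf of slope less than $-\nu$. So all slopes of $M$ lie in $[-\nu,0]$, and lemma~\ref{squares} gives $e(M)\ge-c(M)$. Moreover $c(M)\le c(M_0)$, because $c_1(Y)\ge0$. Thus $f(M[1])$ is an integer, and is at least $-(d+1)c(M_0)$.

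Choose a quotient for which $f(M[1])$ is least, and among these one for which $M$ has least rank. Then $f(M[1])\le f(M_0[1])<0$, so $M\neq0$. A subobject of $M[1]$ with $f>0$ would give a quotient with a smaller value of $f$, so $M[1]$ is $d$-bounded. Suppose the first Harder--Narasimhan factor $I$ of $M$ had slope zero. Then $f(I[1])=e(I)\ge0$, and the quotient $(M/I)[1]$ would contradict the choice of $M$.
\end{proof}

\begin{lem}\label{twist}
If $M\in\cF$ and $M[1]$ is $d$-bounded, then $M(-1)[1]$ is $d$-bounded.
\end{lem}
\begin{proof}
The Euler sequence gives
\[0\to M(-1)\to M^{N+1}\to M\otimes Q\to0.\]
The resulting map $M(-1)[1]\to M[1]^{N+1}$ has cone $(M\otimes Q)[1]$. Its kernel in $\cA$ is therefore the largest subsheaf $P\subset M\otimes Q$ that belongs to $\cT$. Its image is $d$-bounded, so it suffices to show that $P$ is $d$-bounded.

By the Koszul complex, $Q$ is a subbundle of a direct sum of copies of $\OO(1)$. Hence $P$ is torsion-free, with slopes at most $1$. A subobject $Y\subset P$ in $\cA$ is a sheaf in $\cT$, and the kernel of the map of sheaves $Y\to P$ is $\cH^{-1}(P/Y)\in\cF$. So $Y$ is torsion-free and its slopes $x_i$ lie in $(0,1]$. By lemma~\ref{squares},
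\[2\ch_2(Y)\le\sum x_i^2\le\sum x_i\le d\,c_1(Y).\qedhere\]
\end{proof}

Let $\pi:\pp^N\to\pp^N$ be the finite flat map $(X_0^d:\cdots:X_N^d)$. The characteristic may divide $d$.

\begin{lem}\label{newton}
For every coherent sheaf $M$, the sheaf $\pi^*\pi_*M$ is a direct summand of an iterated extension of sheaves $g^*M(-j)$, where $j\ge0$ and $g$ is a diagonal automorphism of $\pp^N$.
\end{lem}
\begin{proof}
Let $\Gamma$ be a finitely generated graded $R$-module whose sheaf is $M$, and put $R':=K[X_0^d,\ldots,X_N^d]$. Then $\pi^*\pi_*M$ is the sheaf of $R\otimes_{R'}\bigoplus_k\Gamma_{dk}$. This module is a direct summand of
\[R\otimes_{R'}\Gamma=\Gamma[T_0,\ldots,T_N]\big/\big(T_0^d-X_0^d,\ldots,T_N^d-X_N^d\big),\]
on which $R$ acts through the variables $T_i$. Write $t^d-1=\prod_{l=1}^d(t-\zeta_l)$, and put
\[P_\alpha:=\prod_{i=0}^N\prod_{l=1}^{\alpha_i}(T_i-\zeta_lX_i),\qquad
\alpha\in\{0,\ldots,d-1\}^{N+1}.\]
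As a vector space, $R\otimes_{R'}\Gamma=\bigoplus_\alpha P_\alpha\Gamma$. We have
\[T_iP_\alpha=\zeta_{\alpha_i+1}X_iP_\alpha+P_{\alpha+\epsilon_i},\]
where $\epsilon_i$ is the $i$th unit vector and the last term is zero if $\alpha_i=d-1$. So the subspaces $\bigoplus_{|\alpha|\ge j}P_\alpha\Gamma$ are submodules. The $j$th quotient of this filtration is a sum of copies of $\Gamma(-j)$, on each of which $T_i$ acts as $X_i$ times a root of unity.
\end{proof}

These lemmas combine with proposition~\ref{variance} as follows.

\begin{p}\label{push}
Let $M$ be torsion-free with all slopes negative, and suppose that $M[1]$ is $d$-bounded. Then all slopes of $\pi_*M$ are at most $-\frac1N$.
\end{p}
\begin{proof}
By lemmas~\ref{twist} and~\ref{newton}, $\pi^*\pi_*M$ is torsion-free with negative slopes, and $\pi^*\pi_*M[1]$ is $d$-bounded. Let $A$ be the first Harder--Narasimhan factor of $\pi_*M$, and let $-\nu$ be its slope. By remark~\ref{facts}, $\pi^*A$ is the first Harder--Narasimhan factor of $\pi^*\pi_*M$. Hence $\nu>0$, and $\pi^*A[1]$ is a subobject of $\pi^*\pi_*M[1]$ in $\cA$. Therefore
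\[0\ge f(\pi^*A[1])=d^2\big(e(A)-c(A)\big).\]
By~(\ref{translate}), this says that $2\Delta(A)\le\nu(1+\nu)$. If $\nu\ge1$ there is nothing to prove. Otherwise proposition~\ref{variance} gives $(N+1)(1-\nu)\le(N-1)(1+\nu)$, that is, $\nu\ge\frac1N$.
\end{proof}

\section{Semistable sheaves of small slope}
\label{small}

We can now show that, once the slope is below a constant times $d^{1-N}$, the expression~(\ref{syzinv}) is a lower bound for all semistable sheaves.

\begin{p}\label{key}
Let $N\ge2$ and $d\ge1$ be integers. If $E$ is a semistable sheaf on $\pp^N$ and $\nu:=\|\mu(E)\|$ satisfies
\[0<\nu\le\frac1{4N^2d^{N-1}},\qquad\text{then}\qquad\Delta(E)\ge\frac{\nu(d+\nu)}2.\]
\end{p}
\begin{proof}
After twisting, and dualizing if necessary, we may assume that $\mu(E)=-\nu$. Suppose the conclusion fails. By~(\ref{translate}), lemma~\ref{minimal} applies to $E$. Let $M$ be the sheaf it provides, of rank $r$, and write $c=c(M)$ and $e=e(M)$. Then
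\begin{equation}\label{known}
0<c\le\nu r,\qquad e<dc.
\end{equation}
Let $a=(a_1,\ldots,a_r)$ be the splitting type of $M$ on a general line. The slopes of $M$ lie in $[-\frac12,0)$, so lemma~\ref{squares} gives
\begin{equation}\label{asmall}
\sum a_i^2\le c+e<2dc.
\end{equation}
Choose coordinates so that $M$ is locally free along $L:=\{X_2=\cdots=X_N=0\}$, with splitting type $a$ on $L$. Define $\pi$ in these coordinates, and put
\[M':=\bigoplus_{i=1}^r\OO_{\pp^N}(a_i),\qquad V:=\pi_*M,\qquad W:=\pi_*M'.\]
The monomials with all exponents less than $d$ are a basis of $R$ over $K[X_0^d,\ldots,X_N^d]$. Hence $W=\bigoplus_j\OO(y_j)$, where $y$ lists the numbers
\begin{equation}\label{list}
\frac{a_i-|\alpha|}d,\qquad 1\le i\le r,\quad\alpha\in\{0,\ldots,d-1\}^{N+1},\quad d\mid a_i-|\alpha|.
\end{equation}
Let $x$ be the sequence of slopes of $V$. We compare $x$ with $y$ in three steps.

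\bigskip
\noindent{\sc Step 1:} $x\prec y$. The scheme $\pi^{-1}(L)$ is the thickening of $L$ defined by $X_2^d,\ldots,X_N^d$. So $V$ is locally free along $L$, and $V|_L=\pi_*\big(M|_{\pi^{-1}(L)}\big)$. The powers of the ideal of $L$ filter $M|_{\pi^{-1}(L)}$, and the associated graded sheaf is
\[\bigoplus_{0\le\alpha_2,\ldots,\alpha_N<d}M|_L(-\alpha_2-\cdots-\alpha_N).\]
Now $\pi_*\OO_L(k)$ is the sum of the line bundles $\OO_L\big(\frac{k-\alpha_0-\alpha_1}d\big)$, over those $0\le\alpha_0,\alpha_1<d$ for which the degree is an integer. Therefore $V|_L$ is an iterated extension of the line bundles $\OO_L(y_j)$, and remark~\ref{order} gives $x\prec y$.

\bigskip
\noindent{\sc Step 2:} an upper bound for the area between $\Phi_x$ and $\Phi_y$. The sheaves $M'$ and $M$ have the same rank and first Chern class. So, in the Grothendieck group of $\pp^N$,
\[[M']-[M]=\sum_{k=2}^Nn_k[\OO_{\Lambda_k}],\qquad 2n_2=\sum a_i^2+e,\]
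where $\Lambda_k$ is a coordinate subspace of codimension $k$. By~(\ref{known}) and~(\ref{asmall}), $2n_2<3dc$. Since $\pi_*\OO_{\Lambda_k}$ is a bundle of rank $d^{N-k}$ on $\Lambda_k$, we get $\ch_2(W)-\ch_2(V)=d^{N-2}n_2$. We also have $\sum y_j^2=2\ch_2(W)$, and $\sum x_j^2\ge2\ch_2(V)$ by lemma~\ref{squares}. Thus~(\ref{area}) yields
\begin{equation}\label{upper}
2\int_{\mathbb{R}}(\Phi_y-\Phi_x)\,dt\le2d^{N-2}n_2<3d^{N-1}c.
\end{equation}

\bigskip
\noindent{\sc Step 3:} a lower bound for the same area. Let $r_+$ be the number of indices $i$ with $a_i\ge0$. Each of them contributes a non-negative entry to~(\ref{list}): take for $\alpha_0$ the remainder of $a_i$ modulo $d$, and let the other exponents be zero. Hence $\Phi_y(t)\ge r_+|t|$ for $t\le0$. By proposition~\ref{push}, $\Phi_x(t)=0$ for $t\ge-\frac1N$. Since $\Phi_y\ge\Phi_x$ everywhere by step~1,
\begin{equation}\label{lower}
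2\int_{\mathbb{R}}(\Phi_y-\Phi_x)\,dt\ge2r_+\int_{-1/N}^0|t|\,dt=\frac{r_+}{N^2}.
\end{equation}

\bigskip
From~(\ref{upper}) and~(\ref{lower}) we get $r_+<3N^2d^{N-1}c$. From~(\ref{asmall}) we get $r-r_+<2dc\le N^2d^{N-1}c$. So, by~(\ref{known}),
\[r<4N^2d^{N-1}c\le4N^2d^{N-1}\nu r\le r,\]
which is impossible.
\end{proof}

\section{Stable bundles of small discriminant}
\label{examples}

In this section $N\ge3$ and $\theta:=\frac{N-2}{N-1}$. The first two lemmas allow us to increase the discriminant of a bundle by any rational amount without changing its slope.

\begin{lem}\label{adjust}
For every rational $\varepsilon>0$ there is a stable bundle $B$ on $\pp^N$, trivial on a general line, with $\mu(B)=0$ and $\Delta(B)=\varepsilon$.
\end{lem}
\begin{proof}
Since $N\ge3$, there are integers $D$ and $r$ with $2D=\varepsilon r$ and $N+1<r\le\binom{D+N-1}{N-1}$. Put $\Lambda:=\{X_0=0\}$ and $\Lambda':=\{X_1=0\}$. Take linearly independent forms $u_1,\ldots,u_r$ of degree $D$ on $\Lambda$ with no common zero, and let $A$ be the kernel of $u:\OO^r\to\OO_\Lambda(D)$. This is a vector bundle with $H^0(A)=0$. It is generated by the vectors $X_0\epsilon_i$ and $u_j\epsilon_i-u_i\epsilon_j$, where the $\epsilon_i$ are the unit vectors, so $A(D+1)$ is globally generated.

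Let $v=(v_1,\ldots,v_r)$ be a general section of $A(D+1)$. It vanishes nowhere, because $r>N$. The restrictions of the $v_i$ to $\Lambda'$ are linearly independent, because this open condition is met by a suitable multiple of $X_0$. Let $B\subset A(1)$ be the inverse image of the line subbundle of $A(1)|_{\Lambda'}$ spanned by $v$. Then $B$ is locally free, and there is an exact sequence
\[0\to A\to B\to\OO_{\Lambda'}(-D)\to0.\]
It gives $c_1(B)=0$ and $\ch_2(B)=-2D$, so $\Delta(B)=\varepsilon$.

Let a line $L$ meet $\Lambda$ and $\Lambda'$ in distinct points $z$ and $z'$ only. A section of $B(-1)|_L$ is a constant vector that is killed by $u(z)$ and is a multiple of $v(z')$. For general $L$ we have $\sum u_i(z)v_i(z')\ne0$, so there is no such non-zero section and $B|_L$ is trivial.

Suppose that $B'\subset B$ is saturated, of rank $0<s<r$, with $c_1(B')\ge0$. The sheaf $A':=B'\cap A$ is reflexive, and $c_1(A')\ge-1$. Let $A''$ be its saturation in $\OO^r$. It equals $A'$ if the two have the same first Chern class, and it is a constant subbundle if $c_1(A'')\ge0$. As $H^0(A)=0$, we must have $c_1(A')=-1$, and so $B'\ne A'$. Hence $v(z')$ lies in the fibre of $A''$ at a general point $z'\in\Lambda'$. These vectors span $K^r$. Therefore $A''$ is not constant, $c_1(A'')=-1$, and $A''=A'$.

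The Pl\"ucker coordinates of the fibres of $A'$ are thus linear forms. So these fibres are dense in a linear subspace of the Grassmannian of some dimension $k\le N$. Such a linear subspace consists of the $s$-planes lying between two fixed subspaces $U_1\subset U_2$ of $K^r$, with $\dim U_2/U_1=k+1$. Here $U_1\subset H^0(A)=0$ and $U_2=K^r$. This gives $r\le N+1$, contrary to our choice. Hence $B$ is stable.
\end{proof}

\begin{defin}
A pair $(\mu,\Delta)$ of rational numbers \emph{occurs} on $\pp^N$ if there is a semistable vector bundle with this slope and discriminant, which we require to be stable when $K$ has characteristic zero.
\end{defin}

\begin{lem}\label{raise}
Let $F$ be a semistable bundle on $\pp^N$, polystable if the characteristic is zero. Then $(\mu(F),\Delta)$ occurs for every rational $\Delta\ge\Delta(F)$.
\end{lem}
\begin{proof}
In characteristic zero, replace $F$ by a stable summand of least discriminant, which does not increase $\Delta(F)$. If $\Delta=\Delta(F)$ we are done. Otherwise take $B$ as in lemma~\ref{adjust}, with $\varepsilon=\Delta-\Delta(F)$. Then $F\otimes B$ is semistable and has the required invariants.

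It remains to obtain stability in characteristic zero. Write $F\otimes F^\vee=\OO\oplus\bigoplus G_i$, with each $G_i$ stable of slope zero and non-trivial. Each $G_i$ is non-trivial on some line $L_i$ \cite[chapter~I, theorem~3.2.1]{OSS80}. Moving $B$ by a general automorphism of $\pp^N$, we may assume that it is trivial on every $L_i$. Then no $G_i^\vee$ is a summand of the polystable bundle $B\otimes B^\vee$, so $H^0(G_i\otimes B\otimes B^\vee)=0$. Hence $F\otimes B$ is simple. Being polystable, it is stable.
\end{proof}

\begin{lem}\label{binary}
For every rational $0<\mu\le\frac12$ there is a tensor product $F$ of stable bundles on $\pp^N$ with $\mu(F)=\mu$ and $\Delta(F)<3N\mu^\theta$.
\end{lem}
\begin{proof}
Given an integer $m\ge1$, put $d:=\lceil Nm^{1/(N-1)}\rceil$. Since $N!\le N^{N-1}$, we have
\[N\le dm\le\frac{d^N}{N!}<\binom{d+N}N.\]
By proposition~\ref{syz} with $n=dm+1$, and by~(\ref{syzinv}), there is a stable bundle $S_m$ with
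\[\mu(S_m)=\frac1m,\qquad
\Delta(S_m)\le\frac{Nm^{1/(N-1)}+2}{2m}\le\frac{5N}6\,m^{-\theta}.\]
Let $b$ be the denominator of $\mu$. For each $k\ge1$ we can write $\mu$ as a sum of distinct powers $2^{-j}\le\mu$ and of fewer than $b$ copies of $1/(2^kb)$. Let $F$ be the tensor product of the corresponding bundles $S_m$. It has slope $\mu$, and
\[\Delta(F)\le\frac{5N}6\left(\frac{\mu^\theta}{1-2^{-\theta}}+b\,(2^kb)^{-\theta}\right).\]
As $\theta\ge\frac12$ and $\frac56(2+\sqrt2)<3$, this is less than $3N\mu^\theta$ for large $k$.
\end{proof}

We now have everything needed for the main theorem.

\begin{te}\label{main}
Let $N\ge3$, let $\theta=\frac{N-2}{N-1}$, and let $\mu$ and $\Delta$ be rational numbers.
\begin{enumerate}
\item[(a)] Every semistable sheaf $E$ of slope $\mu$ on $\pp^N$ satisfies $\Delta(E)\ge\frac1{24}\|\mu\|^\theta$. Conversely, $(\mu,\Delta)$ occurs on $\pp^N$ whenever $\Delta\ge3N\|\mu\|^\theta$.
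\item[(b)] We have $|\delta_N(\mu)-\delta_N(\mu')|\le3N\|\mu-\mu'\|^\theta$ for all $\mu'\in\qq$, and $\delta_N$ is not H\"older continuous of any exponent greater than $\theta$.
\item[(c)] If $N\mu\in\zz$, then $(\mu,\Delta)$ occurs on $\pp^N$ if and only if
\[2\Delta\ge\tfrac{N+1}{N-1}\,\|\mu\|\big(1-\|\mu\|\big).\]
\item[(d)] Let $\mu\notin\zz$. If $2\Delta>\|\mu\|(1-\|\mu\|)$, then $(\mu,\Delta)$ occurs on all projective spaces of large enough dimension. Otherwise no semistable sheaf on a projective space of dimension at least two has these invariants.
\end{enumerate}
\end{te}
\begin{proof}
In (a), (c) and (d) we may twist and dualize, and so assume that $0\le\mu\le\frac12$.

(a) The case $\mu=0$ follows from proposition~\ref{variance} and from lemma~\ref{raise} with $F=\OO$. Let $\mu>0$, and put $\lambda:=(4N^2\mu)^{-1/(N-1)}$. If $\lambda\ge1$, proposition~\ref{key} with $d=\lfloor\lambda\rfloor\ge\lambda/2$ gives $\Delta(E)\ge\lambda\mu/4$. If $\lambda<1$, proposition~\ref{variance} gives $\Delta(E)\ge\mu/4\ge\lambda\mu/4$. Since $4N^2\le6^{N-1}$, we have $\lambda\mu/4\ge\mu^\theta/24$. The converse follows from lemmas~\ref{binary} and~\ref{raise}.

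(b) Tensor products give $\delta_N(\mu)\le\delta_N(\mu')+\delta_N(\mu-\mu')$, and the same holds with $\mu$ and $\mu'$ exchanged. The upper bound in (a) now gives the estimate. The lower bound in (a), together with $\delta_N(0)=0$, excludes larger exponents.

(c) The condition is necessary by proposition~\ref{variance}. For $0\le k\le N$, the bundle $\bigwedge^kQ$ has slope $\frac kN$. It is semistable, and in characteristic zero it is polystable, being a summand of $Q^{\otimes k}$. By~(\ref{syzinv}), $\Delta(Q)=\frac{N+1}{2N^2}$, and the splitting principle gives
\begin{equation}\label{wedge}
2\Delta\big(\textstyle\bigwedge^kQ\big)=\dfrac{k(N-k)}{N-1}\cdot2\Delta(Q)
=\dfrac{N+1}{N-1}\cdot\dfrac kN\Big(1-\dfrac kN\Big).
\end{equation}
So the condition is sufficient, by lemma~\ref{raise} with $k=N\mu$.

(d) The second assertion follows from proposition~\ref{variance}. For the first, write $\mu=a/b$ and $aN=kb+d$, with $2\le d\le b+1$. For large $N$ we have $0\le k\le N$ and
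\[N+1\le bN+1\le\tbinom{N+2}2\le\tbinom{d+N}N.\]
Proposition~\ref{syz} with $n=bN+1$ gives a stable bundle $S$ of slope $d/(bN)$, and then $F:=\bigwedge^kQ\otimes S$ has slope $\mu$. As $N\to\infty$, the integer $d$ stays bounded and $k/N\to\mu$. By~(\ref{syzinv}) and~(\ref{wedge}), $2\Delta(F)\to\mu(1-\mu)$. Hence $\Delta(F)\le\Delta$ for large $N$, and lemma~\ref{raise} applies.
\end{proof}

The continuity statement passes to other varieties, and by (b) its exponent is the best possible one in each dimension.

\begin{co}
Let $X$ be a smooth projective variety of dimension $N\ge3$ in characteristic zero, with a very ample divisor $H$. For a bundle $E$ of rank $r$ put
\[\mu(E):=\frac{c_1(E)H^{N-1}}{rH^N},\qquad
\Delta(E):=\frac{\mu(E)^2}2-\frac{\ch_2(E)H^{N-2}}{rH^N},\]
and define $\delta_X$ as in problem~\ref{problem}. Then $|\delta_X(\mu)-\delta_X(\mu')|\le3N\|\mu-\mu'\|^\theta$ for all $\mu,\mu'\in\qq$.
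\end{co}
\begin{proof}
We have $\delta_X\ge0$, by Bogomolov's inequality and the Hodge index theorem. Let $\varphi:X\to\pp^N$ be a finite linear projection. If $E$ and $F$ are semistable bundles on $X$ and on $\pp^N$, then $E\otimes\varphi^*F$ is semistable \cite[chapter~3]{HL10}. It has slope $\mu(E)+\mu(F)$ and discriminant $\Delta(E)+\Delta(F)$. Taking $E=\OO_X$ shows that $\delta_X$ is finite, and in general we get $\delta_X(\mu)\le\delta_X(\mu')+\delta_N(\mu-\mu')$. Now apply theorem~\ref{main}(a).
\end{proof}

\begin{ob}
For fixed $N\ge3$ and $N\mu\notin\zz$ we have not found the exact value of $\delta_N(\mu)$, and the constants in theorem~\ref{main}(a) are not optimal. In particular, we do not know whether the syzygy bundle of all monomials of degree $d$ has the least discriminant for its slope. For $d=1$ it does, by theorem~\ref{main}(c).
\end{ob}

\end{document}
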